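\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\done}{\hfill$\Box$\par\medskip}

\title{Ergodic components carried by inflection points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lyubich proved that a smooth interval map with non-flat critical points has, outside the trivial part of its dynamics, at most as many ergodic components as critical points. We bring this theorem to an exact form: for given numbers of extrema and of inflection points, we find all possible numbers of attractors of each kind. The new fact is that an inflection point alone can carry a wild Cantor attractor. In particular, there is a real polynomial for which the limit set of almost every point contains no extremum. This answers a question of Lyubich. There are also analytic coverings of the circle with any prescribed number of wild attractors.
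\end{abstract}

\begin{center}{\bf Notations}\end{center}

$[x,y]$ is the closed interval between $x$ and $y$, in either order;

$\omega(x)$ is the set of limit points of the orbit of $x$;

${\rm rl}(A)=\{x:\omega(x)\subset A\}$ is the realm of attraction of $A$;

$Sh$ is the Schwarzian derivative of $h$;

$T_N$ is the Chebyshev polynomial of degree $N$ on $[-1,1]$.

\section{Statement of the results}

The attractors of Milnor [M] describe the fate of Lebesgue typical orbits. For interval maps with negative Schwarzian derivative they were studied by Blokh and Lyubich (see [BL]). Lyubich [L] then treated the class $\A$ of $C^2$ self-maps of a compact interval with finitely many critical points, all non-flat. Non-flat means that in suitable $C^2$ charts the map is $\pm|x|^r$, where $r\ge2$ and the sign may depend on the side of $0$. We take the critical points to be interior, so that each is an {\em extremum} or an {\em inflection point}.

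Let $\Lambda(f)$ be the set that remains after removing the interiors of the realms of periodic orbits, and the points which fall inside periodic intervals with a monotone return map. The following statement collects Theorems 1, 2, 4, 5 and Corollary 1.1 of [L]. A later approach, through real bounds, is due to van Strien and Vargas [SV].

\head{Theorem A.}{\em For $f\in\A$ there are finitely many infinite compact invariant sets $A_1,\dots,A_t$ (the attractors) with these properties.

{\rm(i)} For almost every $x$, $\omega(x)$ is a periodic orbit or one of the $A_k$. The sets ${\rm rl}(A_k)\cap\Lambda(f)$ have positive measure and are the ergodic components of $f|\Lambda(f)$.

{\rm(ii)} Each $A_k$ contains a critical point, and is a cycle of transitive intervals or a minimal Cantor set.

{\rm(iii)} Two attractors have finite intersection, and a Cantor attractor meets no other.

{\rm(iv)} $t$ is at most the number of critical points in $\Lambda(f)$.}

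\medskip
A Cantor attractor is {\em Feigenbaum-like} if it is the intersection of nested cycles of intervals with growing periods, and {\em wild} otherwise. We say that $f$ has {\em type} $(p,q,w)$ if it has $p$ interval attractors, $q$ Feigenbaum-like attractors and $w$ wild ones.

Attractors of the first two kinds always contain an extremum. The Problem in [L, \S5] asks whether $\omega(x)$ contains an extremum for almost every $x\in\Lambda(f)$. If it did, inflection points could be dropped from the count in (iv). We show that every one of them may have to be counted, and we determine all the possibilities.

\begin{Theorem}
Let $d\ge1$ and $m\ge0$. A triple $(p,q,w)$ of non-negative integers is the type of a map $f\in\A$ with exactly $d$ extrema and $m$ inflection points if and only if
\begin{equation}\label{types}
p+q\le d\qquad\mbox{and}\qquad p+q+w\le d+m .
\end{equation}
Every such triple is realized by a $C^\infty$ map.
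\end{Theorem}

\head{Corollary 1.1.}{\em For these maps the number of ergodic components of $f|\Lambda(f)$ takes exactly the values $0,1,\dots,d+m$. In particular, it is unbounded among maps with a single extremum.}

\medskip
The inequalities (\ref{types}) follow easily from Theorem A. What is new is that there are no further restrictions. The phenomenon behind this occurs in explicit analytic families.

\begin{Theorem}
For every sufficiently large odd $\ell$ there are $N$ and $\alpha$ such that the polynomial
\[f(x)=T_N\big(x^\ell+\alpha(1-x^{2\ell})\big)\]
has the following properties on $[-1,1]$.

{\rm(i)} $f$ is topologically conjugate to $T_N$, and $0$ is its only critical point that is not an extremum.

{\rm(ii)} $\omega(0)$ is a minimal Cantor set containing no extremum.

{\rm(iii)} $\omega(x)=\omega(0)$ for almost every $x\in[-1,1]$.
\end{Theorem}

\begin{Theorem}
For every $m\ge1$ and every sufficiently large odd $\ell$ there are $\alpha$ and $\kappa$ such that
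\[f(t)=\alpha+\kappa\int_0^t\sin^{\ell-1}u\,du\]
defines a covering of $\mathbb R/m\pi\mathbb Z$ which is topologically conjugate to an expanding map $t\mapsto Nt$ and has exactly $m$ ergodic components. They are the realms of $m$ disjoint minimal Cantor sets, one through each critical point.
\end{Theorem}

\head{Remark 1.1.}The answer to the Problem stays negative if all inflection points are required to be cubic. Take $\ell=3^n$ in Theorem 2 and factor $x^\ell$ into $n$ cubings. Let the resulting $n$ factors of $f$ act cyclically between $n$ disjoint copies of $[-1,1]$, and fill the gaps with a map having only quadratic critical points. This device comes from [BKNS].

\head{Remark 1.2.}The order $\ell$ and the degree $N$ in our examples are very large, and we do not estimate the least possible order.

\medskip
The paper is arranged as follows. In \S2 we collect distortion estimates and state a proposition about maps with two increasing branches. In \S3 we choose the combinatorics of the critical orbit and prove bounds that do not depend on $\ell$. In \S4 these bounds are used to move a set of positive measure toward the critical point. The theorems are deduced in \S5.

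Wild attractors were discovered by Bruin, Keller, Nowicki and van Strien [BKNS] for Fibonacci unimodal maps of high order; see [Br], [DG], [J] for later examples. All of these contain an extremum. The closest work on inflection points concerns Fibonacci coverings of the circle. Colli, do Nascimento and Vargas [CNV] showed that, with negative Schwarzian derivative and order $\ell\le2$, such coverings have absolutely continuous invariant probabilities. Levin and \'Swi\c{a}tek [LS1, LS2] studied the limit $\ell\to\infty$ in search of a wild attractor. They found that the relevant drift has a finite limit, unlike in the unimodal case. Numerical work is reported to give it a negative sign, which indicates no wild attractor [Se].

We take from [KN] and [BKNS] the plan of reading an induced map as a random walk whose drift grows with $\ell$. The growth argument for short intervals in Lemma 4.3 is the usual one for piecewise expanding maps [LY]. The new ingredients are the recursion (\ref{rec}), which replaces the Fibonacci rule, and the bounds that it allows.

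\section{Preliminaries}

Two more known results will be used in \S5.

\head{Theorem B}[BKNS]. {\em For large even $r$, some polynomial $x^r+c$ has an invariant interval on which it is unimodal with a wild attractor.}

\head{Theorem C}([Si], [MMS]; see [MS]). {\em Let $f$ be a non-invertible real analytic map of an interval or a circle with $Sf<0$. Then every non-repelling cycle attracts a critical or boundary point, and $f$ has no wandering intervals.}

\medskip
If all cycles of such a map are repelling, there is thus no interval on which all iterates are injective. In that case a map with full laps, or a covering, is conjugate to its piecewise linear or linear model.

Let $\ell$ be large, and put
\[P(x)={\rm sign}(x)|x|^\ell,\qquad W(x)=\ell\log|x|,\qquad W(0)=-\infty .\]
Until the end of \S4, {\em length, distance and neighbourhood refer to the metric $|dW|$}, unless called Euclidean. We write $\rho(x,y)$ for distance and $\|I\|$ for length. An interval containing $0$ has infinite length. The derivative in this metric is
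\[\partial h(x)=|xh'(x)/h(x)| .\]

Let $\K(K)$ be the class of $C^3$ maps $h$ of an open interval $K$ into $\mathbb R$ with $h'>0$ and $Sh\ge0$. These classes are stable under composition, and contain $P^{-1}$ on either half-line. For $h\in\K(K)$ the function $(h')^{-1/2}$ is concave. This gives the Koebe inequality: if $(u,u')\subset K$ and $u<x<y<u'$, then
\begin{equation}\label{koebe}
\Big(\frac{x-u}{y-u}\Big)^2\le\frac{h'(y)}{h'(x)}\le\Big(\frac{u'-x}{u'-y}\Big)^2 .
\end{equation}
If $h$ vanishes at a point $x\ne0$, set $\beta(h)=\log(|x|h'(x)/\ell)$. By the chain rule,
\begin{equation}\label{chain}
\beta(h\circ G)=\beta(h)+\log\partial G(v),\quad\mbox{where } h(G(v))=0 .
\end{equation}

\head{Lemma 2.1.}{\em Let $h\in\K(K)$ and $1\le\sigma\le\ell$. Let $[x,y]$ have length $0<\rho\le\ell$, and let its open $\sigma$-neighbourhood lie in $K$. Put $\Theta=1+4\rho/\sigma$.

{\rm(i)} On $[x,y]$, $h'$ varies by a factor of at most $\Theta^2$.

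{\rm(ii)} If $h(x)=0$ and $H=P^{-1}\circ h$, then}
\[\Theta^{-3}\le\rho\,\partial H(y)\le\Theta^3,\qquad |W(Hy)-\beta(h)-\log\rho|\le3\log\Theta .\]

\head{Proof.}Let $r=\min(|x|,|y|)$. The Euclidean length of $[x,y]$ is at most $2r\rho/\ell$. Both margins have Euclidean length at least $r\sigma/(2\ell)$. So (\ref{koebe}) gives (i).

For some $z,z'\in[x,y]$ we have $|h(y)|=h'(z)|y-x|=h'(z)|z'|\rho/\ell$. Moreover $|z'|$ can vary only by the factor $e^{\rho/\ell}\le\Theta$. Now (ii) follows from the identities $W(Hy)=\log|h(y)|$ and $\partial H(y)=|y|h'(y)/(\ell|h(y)|)$. \done

\head{Lemma 2.2.}{\em Let $h\in\K(K)$ and $0\in K$.

{\rm(i)} If $h(x)=0$ and $y$ lies strictly between $x$ and $0$, then
\[\partial(P^{-1}\circ h)(y)\le1/\rho(x,y)+1/\ell .\]

{\rm(ii)} Let $K$ contain the $1$-neighbourhood of a point $y\neq0$, and let $0\le t\le\ell-1$. Then the set $\{W\le W(y)-t\}$ carries at least the fraction $1/(2+2t)$ of the measure $h'(z)dz$ on $[0,y]$.}

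\head{Proof.}(i) By (\ref{koebe}), $h'(z)\ge h'(y)y^2/z^2$ on $[x,y]$. Integration gives $|h(y)|\ge|y|h'(y)(1-e^{-\rho/\ell})$ with $\rho=\rho(x,y)$. Use $1-e^{-\tau}\ge\tau/(1+\tau)$.

(ii) Say $y>0$, and put $u=ye^{1/\ell}$. By (\ref{koebe}), $h'(z)(u-z)^2$ does not increase on $[0,y]$. So the fraction is at least the one for the density $(u-z)^{-2}$. That one equals $(e^{1/\ell}-1)/(e^{(1+t)/\ell}-1)\ge1/(2+2t)$. \done

A {\em model family} consists of maps $\chi_0,\chi_1\in\K((-1,1))$ depending on a parameter $a\in[-e^{-0.1},-e^{-0.3}]$. They must be jointly continuous in $(a,x)$ and satisfy

\smallskip
M1. $\chi_1(a)=0$;

M2. $\chi_0<0$ and $\big|\log|\chi_0|+0.2\,\ell\big|\le\sqrt\ell$;

M3. $|\log\chi_i'(0)+0.3\,\ell|\le\sqrt\ell$ for $i=0,1$.

\smallskip\noindent
The simplest example is
\begin{equation}\label{affine}
\chi_0(x)=e^{-0.3\ell}x-e^{-0.2\ell},\qquad\chi_1(x)=e^{-0.3\ell}(x-a).
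\end{equation}

Put $K_1=(-e^{-1/\ell},e^{-0.1-1/\ell})$, $G_i=P^{-1}\circ\chi_i$ and $D_i=G_i(K_1)$. By (\ref{koebe}), $\chi_i'$ varies on $K_1$ by a factor $\ell^{O(1)}$. Hence
\begin{equation}\label{init}
\log\chi_i'=-0.3\,\ell+O(\sqrt\ell)\quad\mbox{on }K_1 .
\end{equation}
So $W=-0.2\,\ell+O(\sqrt\ell)$ on $D_0$, and $W\le-0.3\,\ell+O(\sqrt\ell)$ on $D_1$. The closures of $D_0$ and $D_1$ are therefore disjoint and lie in $K_1$, with $D_0$ on the left.

Let $D=D_0\cup D_1$, and let $g:D\to K_1$ equal $G_i^{-1}$ on $D_i$. Both branches of $g$ are increasing and onto. The only critical point is the inflection point $0\in D_1$.

\head{Proposition 2.1.}{\em If $\ell$ is large enough, every model family contains a parameter with the following properties. The $g$-orbit of $0$ is infinite. The points whose $g$-orbits stay in $D$ forever and accumulate at $0$ form a set of positive measure.}

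\medskip
The proof takes the next two sections. We choose first a large absolute constant $B$, then $s$ large in terms of $B$, and finally $\ell$ large in terms of $s$. The constants in $O(\cdot)$ and $\asymp$ are absolute. The symbol $\sim$ means that a ratio tends to $1$ as $s\to\infty$ with $B$ fixed, uniformly in all other data, including $\ell\ge10s$.

\section{An estimate of the geometry of returns}

Set $s_{-1}=s_0=s_1=\ell/10$ and $s_{j+1}=\max(0.99s_j,s)$ for $j\ge1$. Set $k_1=1$ and $k_j=\lfloor s_j/\log s_j\rfloor$ for $j\ge2$. Define on $K_1$
\begin{equation}\label{rec}
\chi_{j+1}=\chi_j\circ G_{j-1}\circ G_j^{k_j},\qquad G_{j+1}=P^{-1}\circ\chi_{j+1}\qquad(j\ge1).
\end{equation}
Each $G_j$ is a composition of copies of $G_0$ and $G_1$. So it is an increasing inverse branch of an iterate of $g$.

Put $v_{-1}=-1$ and $v_0=e^{-0.1}$. For $j\ge1$ let $v_j$ be the zero of $\chi_j$, if there is one. Thus $v_1=a$. Since $G_j(v_j)=0$, these zeros lie on the orbit of $0$. Let $K_{j+1}$ be the open interval obtained from $[v_{j-1},v_j]$ by removing the closed $1$-neighbourhoods of its ends. For $j=0$ this agrees with \S2. Put
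\[U_j=\{W\le W(v_j)-s_j/2\},\qquad Z_j=G_j(U_j),\]
\[\Phi_j=\{s_j/2\le W(v_j)-W\le3s_j\}.\]
So $U_j$ is a symmetric interval around $0$, and $\Phi_j$ consists of its two end parts. A parameter has {\em depth} $j$ if $v_i$ exists and lies in $Z_{i-1}$ for $1\le i\le j$.

\head{Lemma 3.1.}{\em For a parameter of depth $j\ge1$, with $b_j=\beta(\chi_j)$:

{\rm(a)} $G_j(K_{j+1})$ lies on the side of $0$ opposite to $v_j$, and on it
\[0.9s_j\le W(v_j)-W\le1.1s_j ;\]

{\rm(b)} $W=b_j+O(\log s_j)$ on $G_j(K_{j+1})$;

{\rm(c)} $\|Z_j\|\le B$;

{\rm(d)} $B^{-2}\le s_j\,\partial G_j\le B^3$ on $\Phi_j$.}

\medskip
The points $v_j$ alternate in sign. Each side of $0$ is therefore controlled by Lemma 2.1, applied to $\chi_j$ or to $\chi_{j-1}$. After the first step no Koebe estimate across $0$ is needed, and this is why the bounds do not depend on $\ell$.

\head{Proof.}{\em Step 1. Consequences of {\rm(a)}.} By M2, (a) holds for the index $0$. Suppose it holds up to an index $i\ge0$. Then $v_{-1},\dots,v_i$ alternate in sign, and $W(v_{n-1})-W(v_n)$ lies in $[0.9s_{n-1},1.1s_{n-1}]$ for $0\le n\le i$. So the intervals $K_n$ decrease, the intervals $U_n$ decrease, and $U_i\subset K_{i+1}$. Moreover,
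\begin{equation}\label{room}
\begin{array}{c}
G_i(K_{i+1})\subset\Phi_i\cap\Phi_{i-1},\\[2pt]
\mbox{the $1.5s_i$-neighbourhood of $G_i(K_{i+1})$ lies in $K_{i+1}$.}
\end{array}
\end{equation}
The map $\chi_i$ does not vanish on $K_{i+1}$. Induction in (\ref{rec}) now shows that $G_i$ and $\chi_{i+1}$ belong to $\K(K_{i+1})$.

Assume the lemma for indices below $j$. For $1\le i\le j$ we have $v_i\in Z_{i-1}$. By (\ref{room}), Lemma 2.1(ii) applies to $\chi_i$ with $\sigma=s_i$ and gives
\begin{equation}\label{near}
\partial G_i(x)\asymp1/\rho(x,v_i)\quad\mbox{for }x\in[v_i,0],\ \ 0<\rho(x,v_i)\le5s_i .
\end{equation}

{\em Step 2. The case $j=1$.} Here $W(v_1)=-0.2\,\ell+O(\sqrt\ell)$. On $K_2$ the Euclidean distance to $v_1$ lies between $1/(3\ell)$ and $2$, and $\chi_1'$ varies on $K_1$ by a factor $\ell^{O(1)}$. This gives (b), and with (\ref{init}) it gives (a).

The interval $U_1$ is at Euclidean distance $\asymp1$ from $v_1$, and both are at Euclidean distance $\asymp 1$ from $\pm1$. By (\ref{koebe}), $\chi_1\asymp\chi_1'\asymp\chi_1'(0)$ on $U_1$. Also $|x|\asymp1$ on $\Phi_1$. This gives (c) and (d) for large $B$.

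\smallskip
{\em Step 3. Parts {\rm(b), (c), (d)} for $j\ge2$.} Write $\chi_j=\theta\circ G_{j-1}$, where
\[\theta=\chi_{j-1}\circ G_{j-2}\circ G_{j-1}^{k_{j-1}-1}\in\K(K_j).\]
The interval $G_{j-1}(K_j)$ has length at most $0.2s_{j-1}$, and contains the zero $G_{j-1}(v_j)$ of $\theta$. By (\ref{room}) we may apply Lemma 2.1(ii) to $\theta$ with $\sigma=s_{j-1}$. Setting $L(x)=\|G_{j-1}[x,v_j]\|$, we get for $x\in K_{j+1}$
\begin{equation}\label{log}
W(G_jx)=\beta(\theta)+\log L(x)+O(1),\qquad
\partial G_j(x)\asymp\frac{\partial G_{j-1}(x)}{L(x)} .
\end{equation}

For $x\in K_{j+1}$ the interval $[x,v_j]$ contains a unit interval adjacent to $v_j$, and that interval lies in $\Phi_{j-1}$. So (d) and (a) for $j-1$ give
\[B^{-2}/s_{j-1}\le L(x)\le s_{j-1}.\]
By (\ref{log}), $\|G_j(K_{j+1})\|=O(\log s_j)$. At the point of $K_{j+1}$ at distance $2$ from $v_j$, Lemma 2.1(ii) gives $W\circ G_j=b_j+O(1)$. This proves (b).

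For $x\in U_j$ the interval $[x,v_j]$ lies in $U_{j-1}$. It contains an interval of length $s_j/2$ adjacent to $v_j$, which lies in $\Phi_{j-1}$. So (c) and (d) for $j-1$ give
\begin{equation}\label{Lbound}
1/(3B^2)\le L(x)\le B\qquad(x\in U_j).
\end{equation}
By (\ref{log}), $\|Z_j\|\le\log(3B^3)+O(1)\le B$. This is (c).

On the component of $\Phi_j$ on the side of $v_j$, (\ref{near}) gives $s_j\partial G_j\asymp1$. On the other component the distance to $v_{j-1}$ lies in $[s_{j-1},5s_{j-1}]$. There (\ref{near}) gives $s_j\partial G_{j-1}\asymp1$, so that $s_j\partial G_j\asymp1/L$ by (\ref{log}). Now (\ref{Lbound}) gives (d) for large $B$.

\smallskip
{\em Step 4. Part {\rm(a)} for $j\ge2$.} The statement about sides holds because $G_j$ increases and vanishes at $v_j$. By (b) for $j-1$ and $j$,
\[W(v_j)-W=b_{j-1}-b_j+O(\log s_j)\quad\mbox{on }G_j(K_{j+1}).\]
Since $s_j\le s_{j-1}\le1.02s_j$, it is enough to show that
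\begin{equation}\label{step}
b_{j-1}-b_j\sim s_{j-1}.
\end{equation}
Put $k=k_{j-1}$. By (\ref{chain}),
\[b_{j-1}-b_j=-\sum_{r=0}^{k-1}\log\partial G_{j-1}(G_{j-1}^rv_j)-\log\partial G_{j-2}(G_{j-1}^kv_j).\]
All the points $G_{j-1}^rv_j$ lie in $G_{j-1}(K_j)\subset\Phi_{j-1}\cap\Phi_{j-2}$. If $j\ge3$, then by (d) each of the $k+1$ terms contributes $\log s_{j-1}+O(\log B)$, and (\ref{step}) follows. If $j=2$, then $k=1$ and the first term is $O(\log\ell)$. The last term contributes $0.1\,\ell+O(\sqrt\ell)$ by M2 and (\ref{init}). Again (\ref{step}) follows. \done

\head{Lemma 3.2.}{\em Some parameter has depth $j$ for every $j$.}

\head{Proof.}We construct nested compact intervals $\Delta_j$ of parameters of depth $j$, over which $v_j$ travels from one end of $Z_{j-1}$ to the other. The points and intervals involved depend continuously on $a$. By M2, $v_1=a$ crosses $Z_0$. This gives $\Delta_1$.

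Over $\Delta_j$ we have $G_j(Z_j)\subset Z_j\subset U_{j-1}$. So the non-degenerate interval $Z'=G_{j-1}G_j^{k_j}(Z_j)$ lies in $Z_{j-1}$. By the intermediate value theorem there is a subinterval $\Delta_{j+1}$ over which $v_j$ stays in $Z'$ and travels from one end of it to the other. Then $v_{j+1}=(G_{j-1}G_j^{k_j})^{-1}(v_j)$ does the same in $Z_j$. Take a point of $\bigcap\Delta_j$. \done

We fix such a parameter. The points $v_j$ are distinct, so the orbit of $0$ is infinite.

\section{Transportation of measure to the critical point}

From now on $j$ is so large that $s_{j-2}=s$. Write $k=k_j=\lfloor s/\log s\rfloor$.

\head{Lemma 4.1.}{\em The $20B$-neighbourhood of $Z_j$ lies in $G_j(K_{j+1})$, and on it $\partial(G_j^{-1})\ge s^{2/3}$.}

\head{Proof.}Let $K'\supset U_j$ be the interval of points of $K_{j+1}$ at distance at least $s^{3/4}$ from $v_j$ and from $v_{j-1}$. On the side of $v_j$, Lemma 2.2(i) gives $\partial G_j\le2s^{-3/4}$ in $K'$. On the other side it gives the same bound for $\partial G_{j-1}$, while $L(x)\ge L(0)\ge1/(3B^2)$. By (\ref{log}), $\partial G_j\le s^{-2/3}$ on all of $K'$.

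It remains to check that both components of $K'\setminus U_j$ have $G_j$-images longer than $20B$. On the side of $v_j$ the image has length $\asymp\log s$, by integrating (\ref{near}). On the other side $L\le B$ at the inner end. At the outer end $L$ is at least a constant times $\log s$, by (\ref{near}) for $G_{j-1}$. By (\ref{log}) the image has length at least $\log\log s-O(\log B)$. \done

Call the sequence of maps
\[\chi_j\circ G_{j-1}\circ G_j^r,\qquad r=0,1,\dots,k,\]
the $j$-th {\em block}. It ends with $\chi_{j+1}$. List the blocks one after another as a single sequence $\theta_n$. Let $e_n$ be the zero of $\theta_n$, let $\beta_n=\beta(\theta_n)$, and let $F_n$ be the inverse of $P^{-1}\circ\theta_n$. Then $F_n$ is an increasing branch of an iterate of $g$, and $F_n(0)=e_n$.

If $n$ is in block $j$, then $e_n=G_j^{k-r}(v_{j+1})\in Z_j$. Let $i\in\{j-1,j\}$ be the block of $n-1$. We have
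\[\theta_n=\theta_{n-1}\circ G_i\in\K(K_{i+1}),\qquad F_n=G_i^{-1}\circ F_{n-1},\]
and we take $K_{i+1}$ as the range of $F_n$. Since $e_n\in\Phi_i$, (\ref{chain}) and Lemma 3.1(d) give
\begin{equation}\label{spacing}
\beta_{n-1}-\beta_n=\log s+O(\log B).
\end{equation}
By (\ref{room}), Lemma 2.1(ii) applies to $\theta_n$ on both sides of $e_n$, with $\sigma=s$ and $\rho\le s^{2/3}$. It shows that $F_n(x)$ is defined whenever $W(x)\le\beta_n+\frac12\log s$, and that for such $x\ne0$
\begin{equation}\label{exp}
\rho(F_nx,e_n)\sim\partial F_n(x)\sim e^{W(x)-\beta_n}.
\end{equation}

Put $I_n=\{W\le\beta_n+\log2B\}$. The closures of the two components of $I_{n-1}\setminus I_n$ are the {\em cells} of index $n$. By (\ref{spacing}) the cells have length $\sim\log s$ and tile a punctured neighbourhood of $0$. A cell of index $n$ is {\em good} if it lies on the side of $0$ opposite to $e_n$.

\head{Lemma 4.2.}{\em Let $Q$ be a cell of large index $n$.

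{\rm(i)} $F_n$ is defined on the $2$-neighbourhood of $Q$. There $\partial F_n\ge4$ and $W\circ F_n\le W+4s$.

{\rm(ii)} If $Q$ is good, then $0\in F_n(Q)$. Otherwise $F_n(Q)$ contains the $1$-neighbourhood of a good cell.

{\rm(iii)} Every interval of length $4s$ close enough to $0$ contains the $1$-neighbourhood of a good cell.}

\head{Proof.}Let $i$ and $j$ be the blocks of $n-1$ and $n$.

(i) Let $x$ lie in the $2$-neighbourhood of $Q$. By (\ref{exp}), $F_{n-1}x$ is within $20B$ of $e_{n-1}\in Z_i$. By Lemma 4.1, $F_nx$ is defined and $\partial F_n(x)\ge s^{2/3}\partial F_{n-1}(x)$.

If $W(x)\ge\beta_n+\frac12\log s$, then (\ref{exp}) for $n-1$ and (\ref{spacing}) give $\partial F_n(x)\ge s^{1/6}B^{-O(1)}\ge4$. Otherwise (\ref{exp}) for $n$ gives $\partial F_n(x)\ge B/e^2\ge4$.

Finally, $W(F_nx)\le W(v_{i-1})$. On the other hand, by Lemma 3.1,
\[W(x)\ge b_{i+1}-O(\log s)\ge W(v_{i+2})-O(\log s)\ge W(v_{i-1})-4s .\]

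(iii) The good cells of block $j$ lie opposite to $Z_j$, hence on the side of $Z_{j+1}$. On that side they fill the interval
\begin{equation}\label{goodrange}
b_{j+1}+\log2B\le W\le b_j+\log2B .
\end{equation}
It has length $\sim s$ by (\ref{step}). The side alternates with $j$, so (iii) follows.

(ii) By (\ref{exp}) and Lemma 3.1(c), $F_{n-1}(I_{n-1})\supset Z_i$. Hence $F_n(I_{n-1})\supset U_i\supset U_j$. Also $F_n(I_n)$ lies within $3B$ of $e_n$. As $F_n$ is increasing, the image of the good cell contains $0$.

The image of the other cell contains the interval
\[W(e_n)+3B\le W\le W(e_n)+0.4s\]
on the side of $Z_j$. Since $W(e_n)=b_j+O(\log s)$, this interval overlaps the interval (\ref{goodrange}) of block $j-1$ in length at least $0.3s$. \done

We now define a random walk. A {\em piece} is a closed interval $J$ of length at least $1$, together with a cell whose closed $1$-neighbourhood contains $J$. Pieces have length at most $s$. If the cell has index $n$, write $F_J=F_n$.

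Cut the interval $F_J(J)$ at $0$, and at all endpoints of cells that are at distance at least $1$ from its ends. Attach to each resulting interval a cell containing its midpoint. Since $\|F_J(J)\|\ge4\|J\|$, these intervals are pieces. We call them the {\em children} of $J$.

Let $\hat J$ be the open $1$-neighbourhood of $J$. By Lemma 4.2(i), $F_J(\hat J)$ contains the $1$-neighbourhood of every non-zero point of $F_J(J)$. In particular it contains $\hat J'$ for every child $J'$. As $0\notin\hat J$, the inverse of $F_J$ belongs to $\K(F_J(\hat J))$.

Take a cell $J_0$, and choose $x_0\in J_0$ at random according to normalized Lebesgue measure. Put $x_{n+1}=F_{J_n}(x_n)$, and let $J_{n+1}$ be the child of $J_n$ containing $x_{n+1}$. Define the {\em level} $\xi_n=-\max_{J_n}W$. The process is defined almost surely as long as the level is large, and
\begin{equation}\label{loss}
\xi_{n+1}\ge\xi_n-4s .
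\end{equation}
Composing the inverse branches along the chain gives the following description.
\begin{quote}
$(*)$ Given $J_0,\dots,J_n$, the point $x_{n+1}$ is distributed on $F_{J_n}(J_n)$ with density proportional to $h'$, for some $h\in\K(F_{J_n}(\hat J_n))$.
\end{quote}

\head{Lemma 4.3.}{\em There are $\nu\in\mathbb N$ and $c>0$, depending on $s$ but not on $\ell$, with the following property. Given any $J_0,\dots,J_n$ with $\xi_n$ large enough,}
\[{\rm Prob}\,(\xi_{n+\nu}-\xi_n\ge t-5s\nu)\ge\frac{c}{1+t},\qquad0\le t\le\ell-1 .\]

\head{Proof.}Call a piece $J$ {\em central} if $0\in F_J(J)$. Good cells are central. Call a probability {\em definite} if it has a positive lower bound depending only on $s$. By $(*)$ and Lemma 2.1(i) with $\sigma=1$, the density of $x_{n+1}$ varies by a factor $O(s^2)$ on any subinterval of length at most $8s$. The same holds for its density with respect to $|dW|$.

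Suppose $J=J_n$ is not central, and let $I=F_J(J)$.

If $\|I\|\ge4s$, divide $I$ into intervals with lengths in $[4s,8s]$. By Lemma 4.2(iii), each of them contains a good cell which is a child of $J$. So the next piece is central with definite probability.

If $\|I\|<4s$, every child has definite probability. If there are at most two children, one of them has length at least $2\|J\|$. If there are more, one of them is a whole cell. By Lemma 4.2(ii), a cell is central or has a good cell among its children. In the latter case it is followed by a good cell with definite probability, by the two cases just considered.

The length of a piece can double at most $\log_2s$ times in a row. Put $\nu=\lceil\log_2s\rceil+4$. Then with definite probability one of $J_n,\dots,J_{n+\nu-1}$ is central.

Condition on the history up to the first such piece $J_r$, and on the sign of $x_{r+1}$. Then $x_{r+1}$ is distributed on $[0,y]$, where $y$ is an end of $F_{J_r}(J_r)$. Here $W(y)\le-\xi_r+4s$. By $(*)$ and Lemma 2.2(ii), $W(x_{r+1})\le W(y)-t$ with probability at least $1/(2+2t)$. In that case $\xi_{r+1}\ge\xi_r+t-5s$. For the other steps use (\ref{loss}). \done

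\head{Proof of Proposition 2.1.}Let $Y=\min(\xi_{n+\nu}-\xi_n,\ell)$. By (\ref{loss}), $Y+5s\nu\ge0$. Integrating Lemma 4.3 over $t$ gives, for the conditional expectation,
\[{\rm E}\,Y\ge c\log\ell-5s\nu .\]
Now choose $\ell$ so large that ${\rm E}\,Y\ge1$ and $|Y|\le\ell$. Put $\varepsilon=1/(2\ell^2)$. Since $e^{-u}\le1-u+u^2$ for $|u|\le1$, we get
\[{\rm E}\,(e^{-\varepsilon\xi_{n+\nu}}\mid J_0,\dots,J_n)\le(1-\varepsilon/2)\,e^{-\varepsilon\xi_n}\]
whenever $\xi_n\ge\xi_*$, for a suitable threshold $\xi_*$.

Start from a cell with $\xi_0>\xi_*$, and stop at the first multiple of $\nu$ at which the level is below $\xi_*$. The stopped sequence $e^{-\varepsilon\xi_{\nu n}}$ is a positive supermartingale. So the probability of ever stopping is at most $e^{-\varepsilon(\xi_0-\xi_*)}<1$.

The integral of $e^{-\varepsilon\xi_{\nu n}}$ over the event of never stopping is at most $(1-\varepsilon/2)^ne^{-\varepsilon\xi_0}$. This is summable, so $x_n\to0$ almost surely on that event. Each $F_J$ is a branch of an iterate of $g$. Hence the corresponding points $x_0$ never leave $D$ under $g$, and their orbits accumulate at $0$. \done

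\section{Proof of the main results}

If a cycle of intervals has no extremum in its interior, its return map is monotone and all limit sets in it are finite. Hence an interval attractor has an extremum in its interior, and a Feigenbaum-like attractor contains an extremum.

\head{Lemma 5.1.}{\em Let $f\in\A$, let $c$ be a critical point with infinite orbit, and let $\Sigma$ be a compact set containing no extremum. Suppose that the points whose orbits stay in $\Sigma$ and accumulate at $c$ form a set of positive measure. Then $\omega(c)$ is a wild attractor, and $c\in\omega(c)\subset\Sigma$.}

\head{Proof.}The limit sets of these points are infinite. By Theorem A(i), some attractor contains $c$ and lies in $\Sigma$. It has no extremum, so it is wild. It is minimal, so it equals $\omega(c)$. \done

\head{Proof of Theorem 1.}{\em Necessity.} The second inequality in (\ref{types}) follows from Theorem A(iv). The extrema found above in the interval attractors and the Feigenbaum-like attractors are distinct, by Theorem A(iii). This gives the first inequality.

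\smallskip
{\em Sufficiency.} We modify $T=T_{d+1}$ near $d+m$ points. Let $y_1,\dots,y_d$ be its extrema. Each lands on a fixed endpoint of $[-1,1]$. Take an interior fixed point with negative multiplier. Let $y_{d+1},\dots,y_{d+m}$ be distinct points which first reach it at one and the same positive time.

For each $i$ write $T^{r_i}y_i=z_i$, where $z_i$ is fixed, and let $\tau_i$ be the inverse branch of $T$ fixing $z_i$. Then $\tau_i^ny_i\to z_i$. No point $y_i$ is a forward image of a point $y_{i'}$. So the compact set
\[\Xi=\{T^ny_i,\ \tau_i^ny_i:\ n\ge1,\ 1\le i\le d+m\}\]
contains none of them. Choose disjoint closed intervals $Y_i\subset(-1,1)\setminus\Xi$, with $y_i$ in the interior of $Y_i$.

Fix $i$. Since $T$ is an open map of $[-1,1]$, there are points $u_n\to y_i$ with $T^{r_i}u_n=\tau_i^ny_i$. For large $n$ the first return of $u_n$ to $\bigcup Y_{i'}$ occurs at time $r_i+n$, at the point $y_i$. Let $\eta_n$ be the local inverse of $T^{r_i+n-1}$ which takes $y_i$ to $Tu_n$. It is a diffeomorphism. If $i>d$, its orientation alternates with $n$.

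Next we assign a prototype to each $y_i$.
\begin{itemize}
\item To $p$ of the extrema we assign $1-2x^2$ on $[-1,1]$. To $q$ others we assign the quadratic Feigenbaum map.
\item By (\ref{types}) we can select $w$ of the remaining points. To a selected extremum we assign the map of Theorem B. To any other selected point we assign the map $g$ of Proposition 2.1, for the family (\ref{affine}) with $\ell$ odd.
\item To the rest we assign $x^2$ if $i\le d$, and $x^3$ if $i>d$, on $[-1/2,1/2]$.
\end{itemize}
Conjugate the prototype affinely to a map $\varphi$ living on a very small interval $V$ around $y_i$.

If $i\le d$, put $f=\eta_n\circ\varphi$ on $V$ for one large $n$. Reflect $\varphi$ if necessary, so that $f$ and $T$ have the same kind of extremum. If the prototype is $x^3$, use the same formula, with $\eta_n$ oriented as $T|Y_i$. If the prototype is $g$, take two large indices $n,n'$ with $u_n<u_{n'}$ and with $\eta_n,\eta_{n'}$ oriented as $T|Y_i$. Put $f=\eta_n\circ\varphi$ on the left branch of $\varphi$, and $f=\eta_{n'}\circ\varphi$ on the right one. In all cases $V$ is chosen after the indices.

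The prescribed values are close to $Tu_n$ or $Tu_{n'}$. So they are ordered consistently with the shape of $T|Y_i$ and with its values at $\partial Y_i$. We can therefore extend $f$ to a $C^\infty$ map on $Y_i$ which equals $T$ near $\partial Y_i$ and has no further critical points. Put $f=T$ elsewhere.

Now $f\in\A$ has $d$ extrema and $m$ inflection points. Each $\varphi$ is a return map of $f$, along orbit segments which stay away from the other critical points. Hence the $p+q+w$ non-trivial prototypes give distinct attractors of the required kinds. For the copies of $g$ this follows from Proposition 2.1 and Lemma 5.1.

The remaining critical points belong to superattracting cycles, so they lie outside $\Lambda(f)$. By Theorem A(iv) there are no other attractors. \done

Corollary 1.1 follows by Theorem A(i).

\head{Proof of Theorem 2.}Choose $N\equiv1\pmod 4$ with $N\asymp e^{0.3\ell}$. Then $T_N(y)=\sin(N\arcsin y)$. For integers $0\le r\le e^{0.1\ell}$ it has the increasing inverse branches
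\[\tau_r(x)=\sin\frac{\arcsin x-2\pi r}{N}.\]
They belong to $\K((-1,1))$, because $ST_N<0$.

Put $\alpha=\tau_0(a)$ and $R(y)=y+\alpha(1-y^2)$. As $\alpha=O(1/N)$, the map $R$ is a diffeomorphism of $[-1,1]$, with $R'\asymp1$ and $SR\le0$. Set
\[\chi_1=R^{-1}\circ\tau_0,\qquad\chi_0=R^{-1}\circ\tau_r,\qquad r=\lfloor e^{0.1\ell}\rfloor .\]
We have $\chi_1(a)=0$, $-\chi_0\asymp r/N$ and $\chi_i'(0)\asymp1/N$. So this is a model family, and $g$ is a restriction of $f=T_N\circ R\circ P$. Take the parameter of Proposition 2.1. Lemma 5.1 with $\Sigma=\overline D$ gives (ii).

The map $f$ has $N$ full laps and negative Schwarzian derivative. Its critical points other than $0$ are extrema, and they go to the repelling fixed points $\pm1$. By (ii) and Theorem C all cycles are repelling, and (i) follows.

By (i), an interval attractor would be the whole of $[-1,1]$. It would meet $\omega(0)$, contrary to Theorem A(iii). A Cantor attractor contains a recurrent critical point, so it is $\omega(0)$. Only countably many points tend to cycles. Thus Theorem A(i) gives (iii). \done

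\head{Proof of Theorem 3.}Near $t=0$ we have
\[\int_0^t\sin^{\ell-1}u\,du=\frac{\sin^\ell t}{\ell}\,\Gamma(\sin t),\qquad
\Gamma(y)=\int_0^1\frac{\ell u^{\ell-1}\,du}{\sqrt{1-u^2y^2}} .\]
For complex $|y|\le1/2$ we have $|\Gamma(y)-1|<1/2$. So the function $\phi(t)=10\sin t\;\Gamma(\sin t)^{1/\ell}$ tends to $10\sin t$ on $[-1/4,1/4]$, with all derivatives, as $\ell\to\infty$. For large $\ell$ it follows that $S\phi<0$ there, and that $\psi=\phi^{-1}\in\K((-1,1))$. On this interval $f=\alpha+\kappa'\phi^\ell$, where $\kappa'=\kappa/(\ell\,10^\ell)$.

Choose $\kappa$ so that $\kappa'\asymp e^{0.3\ell}$ and $f(t+\pi)=f(t)+N\pi$ for an integer $N\equiv1\pmod m$. Then $f$ is a covering of $\mathbb R/m\pi\mathbb Z$ of degree $N$. It commutes with the rotation by $\pi$, and its critical points are the $m$ multiples of $\pi$. Put
\[\alpha=\psi(a),\qquad\chi_1=\frac{\psi-\alpha}{\kappa'},\qquad
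\chi_0=\frac{\psi-\alpha-m\pi\lfloor e^{0.1\ell}\rfloor}{\kappa'} .\]
For large $\ell$ this is a model family, and $f\circ\psi=\psi\circ g$ on $D$. Take the parameter of Proposition 2.1.

Extend $g$ to a map of class $\A$ on $[-1,1]$. By Lemma 5.1 and Theorem A, $A=\omega(0)$ is a minimal Cantor set containing $0$, whose realm has positive measure and is ergodic. It lies in the open set $D$, because $\partial D$ is mapped outside $\overline D$. An orbit tending to $A$ eventually stays in $D$. So these properties depend only on $g$, and they pass to the set $\psi(A)$ for the circle map $f$.

By symmetry we obtain $m$ disjoint minimal Cantor sets $\psi(A)+i\pi$, each with an ergodic realm of positive measure. Their union $\Sigma$ contains all critical orbits. Since $\log f'$ is strictly concave between critical points, $Sf<0$. By Theorem C, $f$ is conjugate to $t\mapsto Nt$.

It remains to show that the union $X$ of the $m$ realms has full measure. Every arc eventually covers the circle, so $X$ has positive measure in every arc. Let $x\notin X$. An orbit tending to $\Sigma$ tends to one of the $m$ sets, so $\omega(x)\not\subset\Sigma$. Hence the orbit of $x$ visits infinitely often the middle half of some arc disjoint from $\Sigma$.

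The corresponding pull-backs of this arc are diffeomorphic, and they shrink to $x$ by the conjugacy. By (\ref{koebe}), $X$ fills a fixed proportion of each pull-back of the middle half. So $x$ is not a density point of the complement of $X$. This complement therefore has measure zero. \done

\end{document}
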